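# Stability of reflectionless soliton systems, uniformly in the number of solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the distance from a Schrödinger potential to the family of $n$-soliton potentials, when $n$ and all the scaling and translation parameters are left free. We show that this distance is controlled, with explicit universal constants, by the deficit in the sharp Lieb–Thirring inequality of exponent $3/2$. The deficit is an integral of the Korteweg–de Vries equation, so the family of multi-solitons is stable uniformly in $n$. In particular, a solution that starts $\varepsilon$-close in $H^1$ to a multi-soliton with scalings at most $1$ stays within $C_\alpha\varepsilon^\alpha$ of a multi-soliton in the supremum norm, for all times and every $\alpha<2/3$. The result extends to infinitely many solitons. A periodic version holds uniformly in the period and in the number of gaps. The proof rests on a Bogomolny identity of higher order for a matrix superpotential.

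## 1 Introduction

Reflectionless Schrödinger operators $H_q=-\frac{d^2}{dx^2}+q$ appear in several parts of mathematical physics. They are generated from the free particle by Crum–Darboux transformations. Their potentials give the multi-soliton solutions of the Korteweg–de Vries (KdV) equation

$$q_t=-q_{xxx}+6qq_x . \tag{1.1}$$

They also saturate the sharp Lieb–Thirring inequality [2, 3] for the negative eigenvalues $-\kappa_j^2$ of $H_q$,

$$\mathcal D(q):=\int q^2\,dx-\frac{16}{3}\sum_j\kappa_j^3\ \ge\ 0 . \tag{1.2}$$

An $n$-soliton potential depends on $n$ scalings and $n$ translations. Arancibia, Mateos Guilarte and Plyushchay [1] showed how these parameters govern the nonlinear supersymmetry of a pair of such systems. That structure belongs to exactly reflectionless potentials. Its physical relevance depends on stability: a wave that is nearly a multi-soliton should remain so.

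For one soliton, stability was proved by Benjamin and Bona [4]. For $n$ solitons it was proved in $H^n$ by Maddocks and Sachs [5], and in $H^1$ and $L^2$ in [6, 7]. Killip and Vişan [8] obtained it in $H^{-1}$, and related variational characterizations are given in [9, 10]. For the cubic Schrödinger and modified KdV equations, Koch and Tataru [11] found estimates that are locally uniform in the scalings for each fixed $n$. Stability of periodic finite-gap waves was studied in [12]. In all these results, the size of the admissible perturbation depends on the number of solitons or gaps. They therefore give no information on the configurations of very many overlapping solitons that make up a soliton gas [13].

In the present paper we obtain estimates in which $n$ does not appear. We call a *multi-soliton* an $n$-soliton potential with any $n\ge0$. All potentials are real.

**Theorem 1.** *For every $q\in L^2(\mathbb R)$ and every $\lambda>0$ there is a multi-soliton $Q$ such that*

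$$q-Q=f+g'+h,\qquad \|f\|_\infty\le4\lambda,\qquad \|g\|_2^2\le\frac{9\,\mathcal D(q)}{\lambda},\qquad \|h\|_{3/2}^3\le\frac{27\,\mathcal D(q)^2}{\lambda}. \tag{1.3}$$

The statement is scale invariant and involves no assumption on the size of $q$. Its main dynamical consequence is the following.

**Theorem 2.** *Let $Q_0$ be a multi-soliton, let $q(t)$ solve (1.1), and suppose that $\|q(0)-Q_0\|_2\le\varepsilon\le1$.*

*(i) For every $t$ there is a multi-soliton $Q_t$ such that $q(t)-Q_t=f+g'$, with $\|f\|_\infty\le7\varepsilon^{2/3}$ and $\|g\|_2\le6\varepsilon^{2/3}$.*

*(ii) Suppose also that the scalings of $Q_0$ are at most $1$ and that $\|q(0)-Q_0\|_{H^1}\le\varepsilon$. Then for every $0<\alpha<2/3$ and every $t$ there is a multi-soliton $Q_t$ with*

$$\|q(t)-Q_t\|_\infty\le C_\alpha\,\varepsilon^\alpha , \tag{1.4}$$

*where $C_\alpha$ depends only on $\alpha$.*

Trace formulas serve as Lyapunov functionals already in [5, 8, 9]. Our matrix superpotential is built from the cumulative masses of the bound states. This device goes back to Benguria and Loss [14], and it was recently extended to many bound states in work on the Lieb–Thirring conjecture [15]. The first of our two Bogomolny identities is of that kind. The second identity, and the resulting bound on $\mathcal D$ by its own gradient, appear to be new. We pass from this bound to an exactly reflectionless potential by a penalization in the spirit of Ekeland's principle [16].

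The paper is organized as follows. In Section 2 we review the soliton family and formulate the questions to be answered. Section 3 contains the two identities, and Section 4 transfers their consequence to periodic potentials. In Section 5 we prove the periodic version of Theorem 1, and in Section 6 we deduce Theorem 1 from it. Section 7 is devoted to the KdV flow. Section 8 explains by examples the three terms in (1.3), and Section 9 concludes. The computation behind the second identity is given in the Appendix.

## 2 Family of reflectionless potentials and its closure

An $n$-soliton potential is given by the Wronskian formula

$$Q=-2\frac{d^2}{dx^2}\ln W(\varphi_1,\dots,\varphi_n),\qquad 0<\kappa_1<\dots<\kappa_n , \tag{2.1}$$

where $\varphi_j=\cosh\kappa_j(x+\tau_j)$ for odd $j$, and $\varphi_j=\sinh\kappa_j(x+\tau_j)$ for even $j$. These are exactly the reflectionless Schwartz potentials, and their eigenvalues are $-\kappa_j^2$ [17]. We denote by $\mathcal R(\Lambda)$ the set of multi-solitons with $H_Q\ge-\Lambda$. We use three known results.

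*Trace formulas* [2]. Let $q$ be a Schwartz potential with transmission amplitude $T(k)$, and put $\ell=-\ln|T|\ge0$. Then

$$\int q+4\sum_j\kappa_j=\frac4\pi\int_0^\infty\ell\,dk,\qquad \mathcal D(q)=\frac{16}\pi\int_0^\infty k^2\ell\,dk, \tag{2.2}$$

$$\mathcal E(q):=\int(q'^2+2q^3)+\frac{64}5\sum_j\kappa_j^5=\frac{64}\pi\int_0^\infty k^4\ell\,dk . \tag{2.3}$$

*Marchenko's theorem* [18]. For a bounded continuous potential, let $\psi_\pm$ be the Weyl solutions, normalized by $\psi_\pm(0)=1$, and put $m_\pm=\psi_\pm'(0)$. Let $\mathcal M(\Lambda)$ consist of the potentials with $H_q\ge-\Lambda$ and

$$m_+(E+i0)=\overline{m_-(E+i0)}\quad\text{for a.e. }E>0 . \tag{2.4}$$

Then $\mathcal M(\Lambda)$ is compact for locally uniform convergence, and it is the closure of $\mathcal R(\Lambda)$. Condition (2.4) holds for every periodic potential whose spectrum contains $[0,\infty)$.

*Darboux transformations* [17, 19]. Let $\varphi>0$ solve $H_q\varphi=-\kappa^2\varphi$, and replace $q$ by $q-2(\ln\varphi)''$. If $\varphi$ is an isolated ground state, this deletes the level $-\kappa^2$. If $-\kappa^2$ lies below the spectrum and $\varphi=c_+\psi_++c_-\psi_-$ with $c_\pm>0$, it inserts this level. The rest of the spectrum is unchanged, and (2.4) is preserved. Each deletion is undone by an insertion, and insertions map multi-solitons to multi-solitons.

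We now introduce the gradient of $\mathcal D$. Write $E_-=\max(-E,0)$, and let $\psi_j$ be the real normalized bound states of $H_q$. Put

$$\rho(x)=(H_q)_-^{1/2}(x,x)=\sum_j\kappa_j\psi_j(x)^2,\qquad r=q+4\rho . \tag{2.5}$$

By Jensen's inequality,

$$\sum_j\kappa_j^3=\sup\sum_j\langle\phi_j,H_q\phi_j\rangle_-^{3/2}, \tag{2.6}$$

where the supremum is over finite orthonormal families in $H^1$, or equivalently in $C_c^\infty$. So this sum is a convex function of $q$. By (1.2) it is locally bounded, and hence continuous, on $L^2$. Taking $\phi_j=\psi_j$ in (2.6) for the potential $q+v$, and using the tangent lines of $E_-^{3/2}$, we get

$$\mathcal D(q+v)\le\mathcal D(q)+2\int rv+\int v^2 . \tag{2.7}$$

We also need a *locality property*. Let $F$ be continuous and vanish for large $E$. If $\|q\|_\infty\le A$, then $F(H_q)(x,x)$ and its $x$-derivative are bounded in terms of $A$ and $F$. Both converge locally uniformly when uniformly bounded potentials converge locally uniformly. To see this, take $c=A+1$ and write

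$$F(H_q)(x,x)=\big\langle\eta_x,(H_q+c)^2F(H_q)\,\eta_x\big\rangle,\qquad \eta_x=\big(1-(H_q+c)^{-1}q\big)(H_0+c)^{-1}\delta_x .$$

The map $x\mapsto(H_0+c)^{-1}\delta_x$ is $C^1$ with values in $L^2$. The remaining operators are uniformly bounded and converge strongly.

The deficit $\mathcal D$ vanishes on every multi-soliton, whatever its parameters. This leads to three questions.

- Does a small deficit force $q$ to be near a multi-soliton, at a rate independent of the number of bound states?
- In which norm can this be true?
- Does it make the whole soliton family uniformly stable under the KdV flow?

## 3 Matrix superpotential and two Bogomolny identities

In this Section $q$ is a Schwartz potential, so it has finitely many bound states. Let $K=\operatorname{diag}(\kappa_j)$, and let $u$ be the column with entries $\sqrt{\kappa_j}\,\psi_j$. Then

$$u''=(q+K^2)u,\qquad \int uu^T=K,\qquad \rho=u^Tu . \tag{3.1}$$

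Define a symmetric matrix $B$ and a vector $e$ by

$$B(x)=K-2\int_{-\infty}^xuu^T,\qquad e=u'-Bu . \tag{3.2}$$

The matrix $B$ decreases from $K$ to $-K$, and

$$B'=-2uu^T,\qquad (B^2+2uu^T)'=2(eu^T+ue^T). \tag{3.3}$$

The three terms of $\int|e|^2$ are

$$\int|u'|^2=-\int q\rho-\operatorname{Tr}K^3,\qquad -2\int u'^TBu=\int u^TB'u=-2\int\rho^2,$$

$$\int u^TB^2u=-\frac16\int(\operatorname{Tr}B^3)'=\frac13\operatorname{Tr}K^3 .$$

Adding them gives the first identity,

$$\mathcal D(q)=\int\big(r^2+8|e|^2\big). \tag{3.4}$$

For a multi-soliton $Q$ the left side vanishes. So (3.3) and (3.4) give

$$Q=-4\rho,\qquad u'=Bu,\qquad B^2-B'=K^2 . \tag{3.5}$$

Thus $B$ is a matrix superpotential with a constant partner potential. For $n=2$, its trace is the function $w$ used in [1].

The last equation implies $2uu^T\le K^2$, that is, $2\sum_j\psi_j^2/\kappa_j\le1$. Hence, for every multi-soliton and every $\Lambda>0$,

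$$0\le4\sum_{\kappa_j^2\le\Lambda}\kappa_j\psi_j(x)^2\le2\Lambda . \tag{3.6}$$

In particular, $-2\kappa_n^2\le Q\le0$.

Let us also record that the system

$$u'=Bu,\qquad B'=-2uu^T \tag{3.7}$$

conserves $B^2+2uu^T$. Repeated differentiation therefore bounds every derivative of $u^Tu$ in terms of the initial values of $\|B\|$ and $|u|$, independently of the dimension. The derivatives of all potentials in $\mathcal R(\Lambda)$, and hence in $\mathcal M(\Lambda)$, are thus bounded in terms of $\Lambda$.

The second identity concerns the next integral of motion (2.3). For every Schwartz potential,

$$\mathcal E(q)=\int\Big(\frac43r'^2+2r^3\Big)-\int\Big(\frac13\big(r'+24\,u^Te\big)^2+24\,\big|2Be-ru\big|^2\Big). \tag{3.8}$$

It is proved in the Appendix. Here the squares enter with a minus sign, so (3.8) bounds $\mathcal E$ from above by an expression in $r$ alone.

The first formula in (2.2) reads $\int r=\frac4\pi\int_0^\infty\ell\,dk$. The Cauchy–Schwarz inequality for the measure $\ell\,dk$ gives $\mathcal D^2\le\mathcal E\int r$. We conclude that

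$$\mathcal D(q)^2\le\Big(\int r\Big)\int\Big(\frac43r'^2+2r^3\Big), \tag{3.9}$$

and that both factors are nonnegative. This bound on the deficit by its gradient contains no reference to $n$, to the scalings or to the translations.

## 4 Deficit of a periodic system

The factor $\int r$ in (3.9) measures the response of $\mathcal D$ to a constant shift of the potential. Constants are not in $L^2(\mathbb R)$, so we pass to periodic potentials.

Let $p\in L^2(\mathbb T_L)$, where $\mathbb T_L=\mathbb R/L\mathbb Z$. Let $H_{p,\theta}$ be the Bloch operators on $(0,L)$ with multiplier $e^{i\theta}$. Define

$$\Phi_L(p)=\frac{16}3\int_0^{2\pi}\operatorname{Tr}(H_{p,\theta})_-^{3/2}\,\frac{d\theta}{2\pi}=\frac{16}3\int_0^L(H_p)_-^{3/2}(x,x)\,dx,\qquad \mathcal D_L(p)=\int_0^Lp^2-\Phi_L(p). \tag{4.1}$$

As before, $\rho=(H_p)_-^{1/2}(x,x)$ and $r=p+4\rho$. Norms of periodic functions are taken over one period.

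For a Bloch function $\psi$ the density $|\psi|^2$ is periodic, and

$$\Big|\int_0^Lp\,|\psi|^2\Big|\le C_L\|p\|_{H^{-1}}\|\psi\|_{H^1}^{3/2}\|\psi\|_2^{1/2}. \tag{4.2}$$

By the min–max principle, $\Phi_L$ is therefore bounded on $H^{-1}$-bounded sets and continuous in the $H^{-1}$ norm. The same estimate shows that $\rho$ is bounded. The proof of (2.7), applied for each $\theta$, gives

$$\mathcal D_L(p+v)\le\mathcal D_L(p)+2\int_0^Lrv+\int_0^Lv^2 . \tag{4.3}$$

We now transfer (3.9). Let $p$ be smooth. Let $p_M$ equal $p$ on $[0,ML]$, and be cut off on the two adjacent unit intervals by fixed smooth profiles. Write $\rho_M$ and $r_M$ for the corresponding functions (2.5). The integrands in (3.9) are built from $p_M$, $\rho_M$, their first derivatives, and $(H_{p_M})_-^{3/2}(x,x)$.

By locality, these integrands are uniformly bounded. They approach their periodic counterparts at points of $[0,ML]$ whose distance from both ends tends to infinity. Outside the support of $p_M$ the bound states are pure exponentials, so each integrand is $O(\rho_M)$ there. At the right end $b$ of the support,

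$$\int_b^\infty\rho_M=\frac12\sum_j\psi_j(b)^2 ,$$

which is bounded by locality. The left end is the same.

Hence each of the three quantities in (3.9), divided by $M$, tends to its periodic counterpart. We obtain $\mathcal D_L\ge0$, which is the periodic Lieb–Thirring inequality of [10], and

$$\mathcal D_L(p)^2\le\Big(\int_0^Lr\Big)\int_0^L\Big(\frac43r'^2+2r^3\Big), \tag{4.4}$$

with both factors nonnegative. By density, $\mathcal D_L\ge0$ holds on $L^2(\mathbb T_L)$. By density and locality, (4.4) holds on $H^1(\mathbb T_L)$.

Let $\mathcal F_L$ be the set of smooth $L$-periodic potentials whose spectrum contains $[0,\infty)$. These are finite-gap potentials, and every finite-gap potential of period $L$ belongs to $\mathcal F_L$ after a constant is subtracted. We claim that

$$\mathcal D_L(p)=0\iff p\in\mathcal F_L,\qquad\text{and then } r=0 . \tag{4.5}$$

If $p\in\mathcal F_L$, it is a locally uniform limit of uniformly bounded multi-solitons, by Marchenko's theorem. Then (3.5) and locality give $r=0$, and (4.4) gives $\mathcal D_L(p)=0$.

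Conversely, let $\mathcal D_L(p)=0$. Taking $v=-r$ in (4.3) shows that $r=0$, so $p=-4\rho$. Bloch eigenfunctions have two more derivatives than the potential, and hence $p$ is smooth.

Let $S_M(k)$ be the transfer matrix across the support of $p_M$, in the variables $(\psi,\psi'/k)$. The transmission amplitude of $p_M$ satisfies $4|T|^{-2}=2+\|S_M\|_{\rm HS}^2$. If $k^2>0$ lies in a gap of $H_p$, this grows exponentially with $M$. By (2.2) and Fatou's lemma, such a gap would give $\mathcal D_L(p)=\lim\mathcal D(p_M)/M>0$. This proves (4.5).

## 5 Distance to the finite-gap systems

We can now answer the first question of Section 2 in the periodic case.

**Theorem 3.** *For every $L>0$, $q\in L^2(\mathbb T_L)$ and $\lambda>0$ there are $Q\in\mathcal F_L$, a constant $s\in[0,\lambda]$, and periodic functions $g$ and $h\ge0$ such that*

$$q-Q=s+g'+h,\qquad \|g\|_2^2\le\frac{9\,\mathcal D_L(q)}\lambda,\qquad \|h\|_{3/2}^3\le\frac{27\,\mathcal D_L(q)^2}\lambda . \tag{5.1}$$

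Put $d=\mathcal D_L(q)$. By (4.5) we may assume $d>0$. Set

$$a=\frac{d^{1/3}}\lambda,\qquad b=\frac{\lambda^{1/2}}{3d^{1/6}},\qquad c=\frac{\lambda^{1/3}}{3d^{1/3}} .$$

We minimize

$$J=\mathcal D_L(p)^{1/3}+as+b\|g\|_2+c\|h\|_{3/2},\qquad p=q-s-g'-h, \tag{5.2}$$

over $s\ge0$, $g\in L^2$ and nonnegative $h\in L^{3/2}$ such that $p\in L^2$.

A minimizer exists. Along a minimizing sequence, $s$, $g$ and $h$ are bounded, so $p$ is bounded in $H^{-1}$. Then $\Phi_L(p)$ is bounded, and so is $\|p\|_2^2=\mathcal D_L(p)+\Phi_L(p)$. Along a subsequence, all these objects converge weakly, and $p$ converges strongly in $H^{-1}$. Thus $\Phi_L(p)$ converges, while the norms are weakly lower semicontinuous.

Comparison with $s=g=h=0$ gives $J\le d^{1/3}$ at the minimizer. This yields $s\le\lambda$, both bounds in (5.1), and $d_*:=\mathcal D_L(p)\le d$. By (4.5), it remains to show that $d_*=0$.

Suppose that $d_*>0$. By (4.3) and the concavity of the cube root,

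$$\mathcal D_L(p-\tau v)^{1/3}\le d_*^{1/3}-\frac23\,\tau\,d_*^{-2/3}\int_0^Lrv+O(\tau^2). \tag{5.3}$$

We apply this to three variations, with $\tau\downarrow0$. Replacing $s$ by $s+\tau$ gives

$$\int_0^Lr\le\frac32\,a\,d_*^{2/3}. \tag{5.4}$$

Replacing $g$ by $g\pm\tau\phi$, with $\phi$ smooth, gives $|\int r\phi'|\le\frac32b\,d_*^{2/3}\|\phi\|_2$. So $r\in H^1$ and

$$\|r'\|_2\le\frac32\,b\,d_*^{2/3}. \tag{5.5}$$

In particular $r$ is bounded. Replacing $h$ by $h+\tau r_+^2$, where $r_+=\max(r,0)$, gives

$$\int_0^Lr_+^3\le\Big(\frac32\,c\Big)^3d_*^2 . \tag{5.6}$$

The potential $p=r-4\rho$ is bounded, so $\rho\in C^1$ by locality, and $p\in H^1$. We may therefore insert (5.4)–(5.6) in (4.4). Since $ab^2=1/9$ and $ac^3=d^{-2/3}/27$, we find

$$d_*^2\le\Big(\frac92\,ab^2+\frac{81}8\,ac^3d_*^{2/3}\Big)d_*^2\le\Big(\frac12+\frac38\Big)d_*^2 .$$

This is a contradiction. So $Q=p$ belongs to $\mathcal F_L$, and Theorem 3 is proved.

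## 6 Distance to the multi-soliton systems

We deduce Theorem 1 in two steps. The limit of infinite period first gives a reflectionless potential with a small constant background. We then replace this potential by a finite multi-soliton.

### 6.1 Limit of infinite period

Let $q\in L^2(\mathbb R)$, and let $q_L$ be the periodic extension of its restriction to $[-L/2,L/2]$. For large $L$, any compactly supported trial family in (2.6) satisfies all the Bloch conditions. Hence

$$\limsup_{L\to\infty}\mathcal D_L(q_L)\le\mathcal D(q). \tag{6.1}$$

Theorem 3 gives $Q_L=q_L-s_L-g_L'-h_L\in\mathcal F_L$. On unit intervals, the $L^2$ norms of $q_L$ and $g_L$ and the $L^{3/2}$ norms of $h_L$ are bounded uniformly for large $L$. The usual quadratic form estimates then give $H_{Q_L}\ge-\Lambda_0$, with $\Lambda_0$ independent of $L$. Thus $Q_L\in\mathcal M(\Lambda_0)$.

Along a subsequence, $Q_L\to P\in\mathcal M(\Lambda_0)$ locally uniformly and $s_L\to s\in[0,\lambda]$. We may also assume that $g_L$ and $h_L$, restricted to $[-L/2,L/2]$, converge weakly in $L^2(\mathbb R)$ and $L^{3/2}(\mathbb R)$. In the limit,

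$$q-P=s+g'+h, \tag{6.2}$$

and by (6.1) the functions $g$ and $h$ satisfy the bounds in (1.3).

By (6.2), the convolution of $P+s$ with any test function tends to zero at infinity. Since $P'$ is bounded, $P(x)\to-s$ as $|x|\to\infty$.

### 6.2 Removal of the background

Put $\Lambda=5\lambda/4$. The essential spectrum of $H_P$ is $[-s,\infty)$, so $H_P$ has only finitely many levels $-\kappa_j^2$ below $-\Lambda$. Deleting them by Darboux transformations, we get $\widetilde P\in\mathcal M(\Lambda)$. By Marchenko's theorem, there are $\widetilde Q_i\in\mathcal R(\Lambda)$ converging to $\widetilde P$ locally uniformly.

The potential $P$ is recovered from $\widetilde P$ by finitely many insertions. Apply the same insertions, with the same energies and constants $c_\pm$, to $\widetilde Q_i$. Weyl solutions at an energy below the spectrum depend continuously on the potential. We therefore obtain uniformly bounded multi-solitons $Q_i$ that converge to $P$ locally uniformly. Their levels below $-\Lambda$ are exactly those of $P$.

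The operators $H_{Q_i}$ converge to $H_P$ in the strong resolvent sense, and these levels are uniformly isolated. So the corresponding normalized bound states $\psi_{j,i}$ converge in $L^2$, after a choice of signs. They are bounded in $H^1$, and hence converge uniformly on $\mathbb R$.

By (3.5) and (3.6),

$$Q_i=-4\sum_{\kappa_j^2>\Lambda}\kappa_j\psi_{j,i}^2-R_i,\qquad 0\le R_i\le2\Lambda .$$

The sum converges uniformly on $\mathbb R$. The functions $R_i$ converge pointwise, to a limit with values in $[0,2\Lambda]$. Consequently,

$$\limsup_{i\to\infty}\|Q_i-P\|_\infty\le2\Lambda=\frac52\lambda .$$

Take $Q=Q_i$ with $i$ large, and put $f=s+P-Q$. Then $\|f\|_\infty\le4\lambda$, and (6.2) becomes (1.3). This proves Theorem 1.

## 7 Stability under the KdV flow

Equation (1.1) is globally well posed in $L^2$, on the line and on the circle, and in $H^1$ [20]. Its flow preserves the $L^2$ norm, the spectrum and, in the periodic case, the Bloch eigenvalues. In $H^1$ it also preserves $\int(q'^2+2q^3)$. Thus $\mathcal D$, $\mathcal D_L$ and $\mathcal E$ are integrals of motion.

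### 7.1 Arbitrary scalings

For a multi-soliton $Q_0$ we have $r=0$ and $\mathcal D=0$. So (2.7) gives

$$\mathcal D(q(t))=\mathcal D(q(0))\le\|q(0)-Q_0\|_2^2\le\varepsilon^2 . \tag{7.1}$$

Apply Theorem 1 with $\lambda=\varepsilon^{2/3}$. Then $\|f\|_\infty\le4\varepsilon^{2/3}$, and both $\|g\|_2$ and $\|h\|_{3/2}$ are at most $3\varepsilon^{2/3}$. Let $\chi$ be the indicator function of $[0,1]$, and put $\Theta(x)=(1-x)\chi(x)$. Then

$$h=h*\chi+(h*\Theta)',\qquad \|h*\chi\|_\infty\le\|h\|_{3/2},\qquad \|h*\Theta\|_2\le\|h\|_{3/2} .$$

This absorbs $h$ into the other two terms and proves Theorem 2(i).

The same argument applies to periodic waves. Write $\langle\cdot\rangle$ for the mean over a period. If $Q_0\in\mathcal F_L$ and $\langle(q(0)-Q_0)^2\rangle\le\varepsilon^2$, then (4.3) and Theorem 3 give, for every $t$, a potential $Q_t\in\mathcal F_L$ with

$$q(t)-Q_t=s+g'+h,\qquad 0\le s\le\varepsilon^{2/3},\qquad \langle g^2\rangle^{1/2}\le3\varepsilon^{2/3},\qquad \langle h^{3/2}\rangle^{2/3}\le3\varepsilon^{10/9}. \tag{7.2}$$

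Here only the density of the perturbation needs to be small. The period and the number of gaps are arbitrary.

### 7.2 Bounded scalings and the supremum norm

We now prove Theorem 2(ii). Constants $C$ are universal. Put $v=q(0)-Q_0$. Then $\|v\|_\infty\le1$, and so $H_{q(t)}\ge-2$ for all $t$.

We first bound $\mathcal E$. The function $F(E)=128E_-^{3/2}-\frac{64}5E_-^{5/2}$ is nonnegative and convex on $[-2,\infty)$, and

$$\mathcal E(q)+24\,\mathcal D(q)=\int(q'^2+2q^3+24q^2)-\operatorname{Tr}F(H_q). \tag{7.3}$$

Let $u$, $K$ and $\rho$ refer to $Q_0$. Jensen's inequality gives, as in (2.7),

$$\operatorname{Tr}F(H_{Q_0+v})\ge\operatorname{Tr}F(H_{Q_0})+\int v\,\big(32\,u^TK^2u-192\rho\big).$$

From (3.1) and (3.5) we get $\rho''=4u^TK^2u-12\rho^2$. Therefore

$$-2Q_0''+6Q_0^2+48Q_0=32\,u^TK^2u-192\rho ,$$

and the terms linear in $v$ cancel in (7.3). Since (7.3) vanishes at $Q_0$, and $Q_0\le0$, we obtain

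$$\mathcal E(q(t))=\mathcal E(q(0))\le\int\big(v'^2+6Q_0v^2+2v^3+24v^2\big)\le26\varepsilon^2 . \tag{7.4}$$

Fix $t$. The functional $\mathcal E$ is continuous on $H^1$, because $\sum\kappa_j^5$ is convex and locally bounded. So we can choose a Schwartz potential $p$, arbitrarily close to $q(t)$ in $H^1$, with

$$\|p-q(t)\|_\infty\le\varepsilon,\qquad H_p\ge-4,\qquad \mathcal D(p)\le2\varepsilon^2,\qquad \mathcal E(p)\le27\varepsilon^2 .$$

From now on $u,K,B,e,\rho,r$ refer to $p$.

By (3.4), $\|r\|_2+\|e\|_2\le C\varepsilon$. Also $\|B\|\le\|K\|\le2$. Integrating the second relation in (3.3), and using $\int uu^T=K$, gives

$$2|u|^2\le\|B^2+2uu^T\|\le\|K\|^2+4\|K\|^{1/2}\|e\|_2\le C .$$

Identity (3.8) can be written as

$$\int r'^2=\mathcal E(p)+\int\Big(16\,r'u^Te+192(u^Te)^2+24|2Be-ru|^2-2r^3\Big).$$

Since $\int|r|^3\le\|r\|_2^{5/2}\|r'\|_2^{1/2}$, it follows that

$$\|r'\|_2\le C\varepsilon,\qquad \|r\|_\infty\le C\varepsilon . \tag{7.5}$$

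As in Section 7.1, there is a multi-soliton $Q$ such that $p-Q=f+g'$, with $\|f\|_\infty+\|g\|_2\le C\varepsilon^{2/3}$. Since $p=r-4\rho$ is bounded, the form estimate gives $H_Q\ge-C$. So every derivative of $Q$ has a universal bound.

It remains to estimate

$$w=-4\rho-Q=f+g'-r$$

at an arbitrary point $x_0$. Let $(\widetilde B,\widetilde u)$ solve (3.7) with the same values as $(B,u)$ at $x_0$. Both pairs are bounded by $C$. The pair $(B,u)$ solves (3.7) up to the forcing term $e$. Gronwall's inequality, in the operator and Euclidean norms, gives

$$\big|\rho-|\widetilde u|^2\big|\le C\varepsilon\quad\text{on }[x_0-1,x_0+1].$$

On this interval, therefore, $w$ is within $C\varepsilon$ of the function $-4|\widetilde u|^2-Q$. The $m$th derivative of the latter is bounded by a constant $C_m$ that depends only on $m$.

Let $\phi$ be smooth and supported in $[-1,1]$, with integral $1$ and vanishing moments of orders $1,\dots,m-1$. Put $\phi_\beta(x)=\beta^{-1}\phi(x/\beta)$, where $0<\beta\le1$. Then

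$$|w(x_0)-w*\phi_\beta(x_0)|\le C_m(\varepsilon+\beta^m),\qquad |w*\phi_\beta(x_0)|\le C_m\,\beta^{-3/2}\varepsilon^{2/3}.$$

The choice $\beta=\varepsilon^{1/m}$ gives $\|w\|_\infty\le C_m\varepsilon^{2/3-3/(2m)}$. Since $p-Q=r+w$ and $m$ is arbitrary, this proves (1.4).

The min–max principle also identifies the scalings of $Q_t$. List the numbers $\kappa_j^2$ of $Q_0$ and of $Q_t$ in decreasing order, and complete both lists with zeros. Corresponding entries then differ by at most $(C_\alpha+1)\varepsilon^\alpha$. So every soliton keeps its amplitude to this accuracy, and any additional solitons are that small.

### 7.3 Infinitely many solitons

The uniformity in $n$ allows us to pass to the closure. Let $Q_0\in\mathcal M(1)$, which need be neither decaying nor periodic, and let $\|v\|_{H^1}\le\varepsilon\le1$. We claim that (1.1) has a unique bounded global solution with $q(0)=Q_0+v$, and that

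$$\sup_{t\in\mathbb R}\ \inf_{Q\in\mathcal M(\Lambda)}\|q(t)-Q\|_\infty\le C_\alpha\varepsilon^\alpha \tag{7.6}$$

with a universal $\Lambda$.

Choose $Q^{(i)}\in\mathcal R(1)$ converging to $Q_0$ locally uniformly, and let $q_i$ solve (1.1) with data $Q^{(i)}+v$. By (7.5) and locality, the functions $q_i(t)$ are bounded and Hölder continuous in $x$, uniformly in $i$ and $t$. Equation (1.1) then gives equicontinuity in $t$. A subsequence converges locally uniformly to a bounded distributional solution. Such solutions are uniquely determined by their initial data [21].

For each $t$, the multi-solitons that approximate $q_i(t)$ in (1.4) lie in the compact set $\mathcal M(\Lambda)$. Passing to a further subsequence proves (7.6).

## 8 Role of the three error terms

One might expect an estimate of Bianchi–Egnell type [22], in which the deficit bounds the squared $L^2$ distance to the optimizers. A periodic example shows that this fails uniformly, and explains the first two terms in (5.1).

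Fix $0\le\beta<\xi^2$, put $L=\pi/\xi$, and consider

$$q_a=-\beta+a\cos2\xi x,\qquad a\to0 .$$

Only the lowest band contributes to $\Phi_L$. For quasi-momenta $k$ in compact subsets of $(-\xi,\xi)$, its energy is

$$k^2-\beta-\frac{a^2}{8(\xi^2-k^2)}+O(a^3).$$

We also have $\int\sqrt{(\beta-k^2)_+}\,(\xi^2-k^2)^{-1}dk=\pi\big(1-\sqrt{1-\beta/\xi^2}\big)$. Hence

$$\mathcal D_L(q_a)=\frac{a^2L}2\sqrt{1-\beta/\xi^2}+o(a^2). \tag{8.1}$$

Suppose that $q_a-Q_a=s_a+g_a'+h_a$, with $Q_a\in\mathcal F_L$ and

$$s_a\le\lambda<\xi^2-\beta,\qquad \|g_a\|_2=O(a),\qquad \|h_a\|_{3/2}=o(a).$$

The potential $Q_a+s_a$ differs from $-\beta$ by $O(a)$ in $H^{-1}$. Its first gap lies near $\xi^2-\beta>s_a$, and must therefore be closed.

By degenerate perturbation theory and (4.2), the length of this gap is twice the modulus of the Fourier coefficient at $2\xi$, up to $O(a^2)$. So the coefficient of $g_a'$ at $2\xi$ is $a/2+o(a)$, and

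$$\liminf_{a\to0}\frac{\|g_a\|_2^2}{\mathcal D_L(q_a)}\ge\frac1{4\xi\sqrt{\xi^2-\beta}} . \tag{8.2}$$

Take $\beta=0$ and let $\xi^2\downarrow\lambda$. Then (8.2) shows that the constant $9$ in (5.1) cannot be lowered below $1/4$. So the order $\mathcal D_L/\lambda$ is optimal.

Take instead $\beta=1$ and let $\xi\downarrow1$. Then the right side of (8.2) diverges. So the shift $s$ cannot be omitted, even when $\|q\|_\infty\le2$ and $L\le\pi$. On the same class, no uniform bound $\operatorname{dist}_{L^2}(q,\mathcal F_L)^2\le C\,\mathcal D_L(q)$ holds.

The term $h$ is needed for high barriers. On the line, let $q$ equal $A$ on $[0,1]$ and vanish elsewhere, so that $\mathcal D(q)=A^2$. Suppose that $h=0$ in (1.3). Since $Q\le0$, we have $g'\ge A-4\lambda$ on $[0,1]$ and $g'\ge-4\lambda$ elsewhere. This forces

$$\|g\|_2^2\ge\frac{(A/2-2\lambda)^3}{12\lambda},$$

which exceeds any fixed multiple of $A^2/\lambda$ when $A$ is large.

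## 9 Discussion and outlook

We showed that one integral of motion controls the distance to the whole family of reflectionless potentials, with constants independent of the number of bound states. The resulting stability holds for overlapping solitons, for coalescing or vanishing scalings, and for infinite soliton gases.

What is stable is the family as a whole. The potentials $Q_t$ in Theorem 2 need not lie on one KdV trajectory, and their scalings are allowed to move slightly. The latter freedom is unavoidable. Two solitons with almost equal scalings never come close to each other. A change of one scaling by $\varepsilon$ lets them approach to a distance of order $\ln(1/\varepsilon)$.

Our results do not contain the theorem of Killip and Vişan [8], which fixes the scalings and admits perturbations in $H^{-1}$. It would be interesting to obtain uniform stability for such rough perturbations. We also do not know whether the exponent $2/3$ in Theorem 2 is optimal. Estimate (8.2) suggests that, for potentials of bounded amplitude, the loss $1/\lambda$ may improve to $1/\sqrt\lambda$.

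Finally, the first order supercharges of [1] are Bogoliubov–de Gennes Hamiltonians, related to $H_q$ by the Miura map. An analog of (3.8) for the AKNS hierarchy would give corresponding uniform estimates for kink–antikink condensates with complex order parameter.

## Appendix

Here we prove (3.8). With the notation of Section 3, put

$$\mu=u^TBu,\qquad \nu=u^TB^2u,\qquad \sigma=u^TK^2u .$$

From (3.1)–(3.3),

$$2u'^TBu=\mu'+2\rho^2,\qquad \rho''=2\big(|u'|^2+q\rho+\sigma\big),\qquad [K^2,B]=-2\big(u'u^T-uu'^T\big). \tag{A.1}$$

The last relation holds because both sides have the same derivative and vanish at $-\infty$.

We compute $\int|Be|^2=\int\big(|Bu'|^2-2u'^TB^3u+u^TB^4u\big)$ term by term. Integrating $(\operatorname{Tr}B^5)'$ and $(u^TB^3u)'$ gives

$$\int u^TB^4u=\frac15\operatorname{Tr}K^5,\qquad -2\int u'^TB^3u=\int u^T(B^3)'u=-\int\big(4\rho\nu+2\mu^2\big). \tag{A.2}$$

An integration by parts gives

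$$\int|Bu'|^2=\int\Big(-q\nu-u^TB^2K^2u+2\rho\,u^TBu'+\mu\rho'\Big)=\int\Big(-q\nu-u^TB^2K^2u+2\rho^3\Big). \tag{A.3}$$

Integrating $(\operatorname{Tr}K^2B^3)'$, we find

$$\int\big(2u^TB^2K^2u+u^TBK^2Bu\big)=\operatorname{Tr}K^5 .$$

On the other hand, by (A.1),

$$u^TBK^2Bu-u^TB^2K^2u=u^TB[K^2,B]u=\mu\rho'-\rho\mu'-2\rho^3 .$$

These two relations yield

$$\int u^TB^2K^2u=\frac13\operatorname{Tr}K^5-\frac23\int\big(\mu\rho'-\rho^3\big). \tag{A.4}$$

Combining (A.2)–(A.4), and using $r=q+4\rho$, we obtain

$$\int|Be|^2=-\frac2{15}\operatorname{Tr}K^5+\int\Big(\frac23\mu\rho'+\frac43\rho^3-r\nu-2\mu^2\Big). \tag{A.5}$$

Next, we have

$$u^TBe=\tfrac12\mu'+\rho^2-\nu,\qquad 2r^3-2q^3=24r^2\rho-96r\rho^2+128\rho^3 .$$

The terms containing $\nu$ cancel in $\int|2Be-ru|^2$, and (A.5) gives

$$\mathcal E(q)+24\int|2Be-ru|^2=\int\Big(q'^2+2r^3+\mu(64\rho'+48r')-192\mu^2\Big). \tag{A.6}$$

One more relation is needed. By (3.1) and (A.1),

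$$\big(u'^TBu'-u^TBK^2u\big)'=q(\mu'+2\rho^2)-u'^T[K^2,B]u-\tfrac12\rho'^2+2\rho\sigma=q\mu'+\rho\rho''-\rho'^2 .$$

Integration gives

$$\int\big(q'\mu+2\rho'^2\big)=0 . \tag{A.7}$$

Finally, $u^Te=\frac12\rho'-\mu$ and $q'=r'-4\rho'$. Expanding both sides, one checks that

$$q'^2+\mu(64\rho'+48r')-192\mu^2=\frac43r'^2-\frac13\big(r'+24u^Te\big)^2+32\big(q'\mu+2\rho'^2\big).$$

Substituting this in (A.6) and using (A.7), we arrive at (3.8).
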